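\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ord}{\mathrm{ord}}

\title[Confluence modulo three]
{Confluence modulo three and\\ mixed Tate motives over $\Z[1/6]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the fundamental group of $\PP^1\setminus\{0,1,2,3,\infty\}$ generates the category of mixed Tate motives over $\Z[1/6]$, and we give an explicit basis of its unipotent periods in all weights. It follows that harmonic polylogarithms at $1/2$ account for all periods of this category.
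\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We compare two graded algebras attached to a finite set $S$ of primes:
\begin{itemize}
\item
The algebra $A_S$ of functions on the unipotent Galois group of mixed Tate motives over $\Z[1/S]$ (\cite{DG}).
\item
Its subalgebra $A_S^{\mathrm{int}}$ generated by the motivic iterated integrals
$$I(a_0;a_1,\dots,a_n;a_{n+1})$$
(\cite{G05}) with $a_i\in\Q$ such that every $a_i-a_j$ is zero or an $S$-unit.
\end{itemize}
The size of the first is known from $K$-theory, while the second consists of explicit elements (cf. \S\ref{sec:recall}). Whether they coincide is the integral form of Goncharov's conjecture (\cite{G95}) that iterated integrals on the line exhaust mixed Tate motives. We answer this question for $S=\{2,3\}$, and then for every $S$ with at most two elements.

\begin{thm}\label{thm:main}
Let $w$ run over all finite concatenations of the sequences
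$$(0),\quad (1),\quad (1,1,2),\quad (1,1,2,1,2),\quad (1,1,2,1,2,1,2),\quad\dots$$
Then the elements $I(0;w;3)$ form a $\Q$-basis of $A_{\{2,3\}}$.
\end{thm}

This has the following consequences.

\begin{cor}\label{cor:main}
Put $Y=\PP^1\setminus\{0,1,2,3,\infty\}$.

{\rm (i).} The motivic fundamental group of $Y$, based at the unit tangent vector at $0$, generates the Tannakian category of mixed Tate motives over $\Z[1/6]$.

{\rm (ii).} Every period of this category is a $\Q[(2\pi i)^{\pm1}]$-linear combination of the series
$$
\sum_{0<n_1<\cdots<n_r}\frac{\epsilon_1^{n_1}\cdots\epsilon_r^{n_r}}{2^{n_r}\,n_1^{k_1}\cdots n_r^{k_r}}
\qquad (r\geqslant0,\ k_i\geqslant1,\ \epsilon_i=\pm1).
$$

{\rm (iii).} For every prime $\ell$, consider the outer action of $G_\Q=\mathrm{Gal}(\overline\Q/\Q)$ on the $\Q_\ell$-unipotent fundamental group of $Y$. The Zariski closure of its image is an extension of $\mathbb G_m$ by the free prounipotent group on generators of degrees $1,1,3,5,7,\dots$.

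{\rm (iv).} Suppose $|S|\leqslant2$. Then $A_S^{\mathrm{int}}=A_S$ if and only if $S$ is $\emptyset$, $\{2\}$ or $\{2,3\}$.
\end{cor}

The equality $A_S^{\mathrm{int}}=A_S$ is due to Brown \cite{B} for $S=\emptyset$ and to Deligne \cite{De10} for $S=\{2\}$. To our knowledge it was not known for any other $S$. The further theorems of this kind in \cite{De10,H24} use non-rational roots of unity and invert at most one prime. Kupers, Rudenko and Sierra \cite{KRS} recently proved Goncharov's conjecture over number fields, but their statement places no restriction on the primes of bad reduction of the integrals.

Such a restriction is needed in the Chabauty--Kim method for the unit equation. There Dan-Cohen (\cite{Da}, Conjecture 2.2.7) conjectures it in bounded weight, with permission to enlarge $S$, and bases have been found by computation in low weights (see \cite{CD}). Theorem \ref{thm:main} supplies a basis over $\Z[1/6]$ in all weights, with no enlargement. We do not settle the case $S=\{2,3,5\}$ or any larger one.

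Our strategy comes from Furusho's proof \cite{F} that the pentagon equation is equivalent to the confluence relations. He plays two projections $\M_{0,5}\to\M_{0,4}$ against each other. An element which dies under a projection lies in a free kernel, and he identifies it by pairing it with words, decomposed along the other projection. We apply this to the point $(0,1,2,3,\infty)$ of $\M_{0,5}$. The marked points $0$ and $3$ are confluent modulo $3$, but the point acquires good reduction at $3$ when either of them is forgotten. So the generator of the motivic Lie algebra which measures ramification at $3$ acts through the kernel of both projections, and the problem reduces to one about a single path over $\Z[1/2]$.

We solve that problem modulo $2$. The use of $2$-adic triangularity goes back to \cite{De10,B}; see also \cite{HS,H26}. The subalgebra generated by $y$ and $[x,y]$ in characteristic $2$ also occurs in the proof \cite{O} of the Deligne--Drinfeld conjecture. The idea of generating the odd motivic generators from finitely many Galois elements is in \cite{Sh}. Here we obtain the subalgebra by comparing the rank of a Galois orbit with its dimension modulo $2$.

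The proof of Theorem \ref{thm:main} has two halves: the path from $-1$ to $2$ detects all motives over $\Z[1/2]$ (Theorem \ref{thm:two}), and a confluence modulo a prime adjoins that prime (Theorem \ref{thm:confluence}). The negative part of Corollary \ref{cor:main} (iv) is Theorem \ref{thm:negative}.

\section{Motivic iterated integrals}\label{sec:recall}
This section collects the facts from \cite{DG}, \S\S1--5, which we use.

Let $G_S=\mathbb G_m\ltimes U_S$ be the Galois group of mixed Tate motives over $\Z[1/S]$ at the de Rham fibre functor, and give $\Q(m)$ the degree $m$. The graded Lie algebra $\g_S$ of $U_S$ is free on generators $\tau_q$ ($q\in S$) of degree $1$ and $\sigma_3,\sigma_5,\dots$ of degrees $3,5,\dots$. We write $\U_S$ for its enveloping algebra, so that $A_S$ is the graded dual of $\U_S$. For $q\notin S$ there is a projection $\g_{S\cup\{q\}}\to\g_S$ killing $\tau_q$. By lifting generators, we identify $\g_{S\cup\{q\}}$ with the free product of $\g_S$ and $\Q\tau_q$.

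Call a finite subset of $\Q$ {\it $S$-integral} if the differences of its distinct elements are $S$-units. Let $D$ be such a set. A {\it base point} is a number $u\in\Q$ such that $D\cup\{u\}$ is $S$-integral. When $u\in D$, it stands for the unit tangent vector at $u$. For base points $u$ and $v$, the linear span of the paths from $u$ to $v$ in $\mathbb A^1\setminus D$, completed at the augmentation ideal, is a pro-motive over $\Z[1/S]$. Its de Rham realization is the completion of the graded $\g_S$-module
$$\Pa^D_{u,v}=\Q\langle e_d : d\in D\rangle .$$
We compose paths from left to right and write $1_{u,v}$ for the empty word. For $\xi\in\g_S$ put $c_{u,v}(\xi)=\xi\cdot1_{u,v}$. The following properties hold.
\begin{itemize}
\item[(P1)]
The concatenation $\Pa_{u,v}\otimes\Pa_{v,s}\to\Pa_{u,s}$, the coproduct of $\Pa_{u,v}$ for which the $e_d$ are primitive, the antipode $\iota:\Pa_{u,v}\to\Pa_{v,u}$, and the map $\Pa^D_{u,v}\to\Pa^{D\setminus\{d\}}_{u,v}$ sending $e_d$ to $0$ are equivariant. The element $e_d\in\Pa_{d,d}$ is killed by $\g_S$.
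\item[(P2)]
We have $c_{u,v}(\tau_q)=\sum_{d\in D}(\ord_q(v-d)-\ord_q(u-d))e_d$, where $\ord_q(0)$ is read as $0$.
\item[(P3)]
Replacing a tangent vector by its negative does not change the action of $\g_S$. For $D=\{0,1\}$, the automorphisms of $\PP^1\setminus\{0,1,\infty\}$ induce equivariant isomorphisms, which permute $e_0$, $e_1$ and $e_\infty=-e_0-e_1$.
\end{itemize}
By (P1), $c_{u,v}(\xi)$ is a Lie polynomial, $c_{u,v}+c_{v,s}=c_{u,s}$, and
\begin{equation}\label{eq:action}
\xi\cdot(e_{a_1}\cdots e_{a_n})=\sum_{i=0}^n e_{a_1}\cdots e_{a_i}\,c_{a_i,a_{i+1}}(\xi)\,e_{a_{i+1}}\cdots e_{a_n}
\end{equation}
in $\Pa_{u,v}$, with $a_0=u$ and $a_{n+1}=v$. This is the infinitesimal form of Goncharov's coproduct (\cite{G05}).

For a word $w=e_{a_1}\cdots e_{a_n}$, let $\langle w\mid f\rangle$ be the coefficient of $w$ in $f$. The integral $I(u;w;v)=I(u;a_1,\dots,a_n;v)\in A_S$ is the linear form
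$$h\mapsto\langle w\mid h\cdot1_{u,v}\rangle\qquad(h\in\U_S).$$

\begin{defn}
The triple $(D;u,v)$ is {\it $S$-free} if $h\mapsto h\cdot1_{u,v}$ is injective on $\U_S$, or equivalently if the $I(u;w;v)$ span $A_S$. A set $B$ of words is an {\it $S$-basis} for the triple if the $I(u;w;v)$ with $w\in B$ form a basis of $A_S$. This means that the triple is $S$-free and that discarding the words outside $B$ maps $\U_S\cdot1_{u,v}$ bijectively onto the span of $B$.
\end{defn}

Every $S$-free triple has an $S$-basis. The next lemma relates paths to outer actions. Let $\f_D\subset\Pa^D_{u,u}$ be the free Lie algebra on the $e_d$, for some $u\in D$.

\begin{lem}\label{lem:outer}
If a homogeneous $\xi\in\g_S$ of degree at least $2$ acts on $\f_D$ as an inner derivation, then $c_{s,t}(\xi)=0$ for all $s,t\in D$.
\end{lem}

\begin{proof}
Let $\xi$ act as $\ad\, h$, with $h$ homogeneous of the same degree. The centralizer of $e_d$ in $\f_D$ is $\Q e_d$. So $\xi\cdot e_u=0$ gives $h=0$. Then $[c_{u,d}(\xi),e_d]=\xi\cdot e_d=0$ gives $c_{u,d}(\xi)=0$ for every $d\in D$.
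\end{proof}

\section{The path from $-1$ to $2$ detects all motives over $\Z[1/2]$}
This section treats the prime $2$. We take $S=\{2\}$ and $D=\{0,1\}$, drop them from the notation, and put
$$x=e_0,\qquad y=e_1,\qquad C=[x,y],\qquad k_\xi(x,y)=c_{0,-1}(\xi).$$

\begin{thm}\label{thm:two}
{\rm (i).} The triple $(\{0,1\};0,-1)$ is $\{2\}$-free.

{\rm (ii).} The set $B$ of all products of the words $x(xy)^j$, $j\geqslant0$, is a $\{2\}$-basis for $(\{0,1\};-1,2)$.
\end{thm}

Part (i) is known from \cite{De10}. It comes out of our argument for (ii).

\subsection{The Galois orbit of a real path}
We bound the span of one Galois orbit from above in characteristic $0$ and from below in characteristic $2$. The two bounds turn out to agree.

Let $\pi$ be the topological fundamental group of $\C\setminus\{0,1\}$ at the tangent vector $-1$ at $0$. Let $p$ be the straight path from this base point to $-1$. Fix $n\geqslant1$ and put
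$$E=\left(\Z_2[\pi]/J^{n+1}\right)p,$$
where $J$ is the augmentation ideal. The group $G_\Q$ acts on $E$ through its action on pro-$2$ paths (\cite{De89}, \S15), and $E\otimes\Q_2$ is the $2$-adic realization of the motive $\Pa_{0,-1}$ truncated above degree $n$. The graded piece $J^mp/J^{m+1}p$ is the degree $m$ part of $\Z_2\langle x,y\rangle$, where $x$ and $y$ now denote the classes of the positive loops around $0$ and $1$.

Let $M\subset E$ be the $\Z_2$-span of $G_\Q\cdot p$. Let $\overline M$ be its image in $E/2E$, with the induced filtration. Define $d_m$ and $N$ by
$$\sum_{m\geqslant 0} d_mt^m=\frac1{1-t-t^2},\qquad N=d_0+\cdots+d_n.$$

Choose an isomorphism over $\Q_2$ between the $2$-adic and the de Rham fibre functors. After adjusting it by $\mathbb G_m$, we may assume that it matches the two meanings of $x$ and $y$ on the graded pieces. It gives a homomorphism $G_\Q\to G_{\{2\}}(\Q_2)$. Complex conjugation $\theta$ goes to an involution $g\epsilon$, where $g$ is unipotent and $\epsilon=-1\in\mathbb G_m$. Since $\epsilon g\epsilon=g^{-1}$, we have $g^{-1/2}(g\epsilon)g^{1/2}=\epsilon$. So after a further adjustment, which is trivial on the graded pieces, $\theta$ acts in degree $m$ by $(-1)^m$. The path $p$ is real, and therefore
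$$p=p_0+p_2+p_4+\cdots\qquad\text{with } p_0=1_{0,-1},\quad \deg p_{2j}=2j.$$

\begin{lem}\label{lem:upper}
The subspace $W=\sum_j(\U\otimes\Q_2)\cdot p_{2j}$ of $E\otimes\Q_2$ contains $M$ and has dimension at most $N$. If its dimension is $N$, then $h\mapsto h\cdot1_{0,-1}$ is injective on $\U$ in degrees at most $n$.
\end{lem}

\begin{proof}
The space $W$ is graded and stable under $\g$, so it is stable under $G_{\{2\}}(\Q_2)$. It contains $p$, and hence $M$. It is a quotient of $\bigoplus_{2j+m\leqslant n}\U_m\otimes\Q_2$. The Lie algebra $\g$ is free on generators of degrees $1,3,5,\dots$, so the Hilbert series of $\U$ is $(1-t^2)/(1-t-t^2)$. Thus the direct sum has dimension $N$. If $\dim W=N$, the quotient map is injective, in particular on the summands with $j=0$.
\end{proof}

Write $\F_2\langle y,C\rangle$ for the subalgebra of $\F_2\langle x,y\rangle$ generated by $y$ and $C$. Order words of equal length lexicographically, with $x<y$. The smallest word of a monomial in $y$ and $C$ is obtained by replacing each $C$ with $xy$, and it determines the monomial. Hence the subalgebra is free on $y$ and $C$, and has dimension $d_m$ in degree $m$.

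\begin{lem}\label{lem:lower}
The space $\gr\,\overline M$ contains the part of $\F_2\langle y,C\rangle$ of degree at most $n$. In particular $\dim\overline M\geqslant N$.
\end{lem}

\begin{proof}
We work over $\F_2$. Let $\alpha\in\pi$ be the positive loop around $0$. Let $\delta$ be the path through the upper half plane from our base point to the tangent vector $-1$ at $1$. Let $\beta\in\pi$ be the loop which follows $\delta$, turns positively around $1$ and comes back along $\delta$.

Complex conjugation fixes $p$, inverts $\alpha$, and sends $\beta$ to the conjugate of $\beta^{-1}$ by $\alpha$ or $\alpha^{-1}$. So $\theta-1$ raises the filtration by one, and on the graded space it induces the derivation $\partial$ with
$$\partial x=x^2,\qquad \partial y=y^2+C.$$

Next take $\rho\in G_\Q$ which fixes $\sqrt{-1}$ and moves $\sqrt2$. Its cyclotomic character $\chi$ is $1$ modulo $4$. Write $\rho(\delta)=f\delta$ and $\rho(p)=f'p$, with $f$ and $f'$ in the pro-$2$ completion of $\pi$. Their classes in $H_1=\F_2x\oplus\F_2y$ are found by pushing the paths to $\mathbb G_m$ with the functions $z$ and $1-z$. Each coordinate is the value at $\rho$ of the quadratic Kummer character of the ratio of the two endpoints.
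\begin{itemize}
\item
For $\delta$ the ratios are $-1$ and $1$. So $f\equiv1$ modulo $J^2$.
\item
For $p$ the ratios are $1$ and $2$. So $f'-1$ has class $y$ in $J/J^2$.
\end{itemize}
We have $\rho(\alpha)=\alpha^\chi\equiv\alpha$ and $\rho(\beta)=f\beta^\chi f^{-1}\equiv\beta$ modulo $J^3$. Hence $(\rho-1)J^m\subset J^{m+2}$. For $a\in J^m$ it follows that
$$(\rho-1)(ap)=(\rho(a)f'-a)p\equiv a(f'-1)p \pmod{J^{m+2}p}.$$
So $\rho-1$ induces right multiplication by $y$ on the graded space.

The space $\gr\,\overline M$ is stable under both induced operators. It is therefore stable under their commutator, which is right multiplication by $y^2+C$. Since it contains $1$, the lemma follows.
\end{proof}

The two lemmas give $N\leqslant\dim\overline M\leqslant\operatorname{rank}M\leqslant\dim W\leqslant N$, so all these numbers are equal. By Lemma \ref{lem:upper}, this proves Theorem \ref{thm:two} (i). The equality $\dim\overline M=\operatorname{rank}M$ says that $E/M$ is torsion-free. Therefore
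\begin{equation}\label{eq:saturated}
M=W\cap E,\qquad \gr\,\overline M=\F_2\langle y,C\rangle_{\leqslant n}.
\end{equation}

\subsection{Generators modulo $2$}
We deduce from \eqref{eq:saturated} that $\g\otimes\Q_2$ has elements whose action modulo $2$ is very simple.

\begin{prop}\label{prop:generators}
For each $j\geqslant0$ there is an element $\xi_j\in\g_{2j+1}\otimes\Q_2$ such that $k_{\xi_j}$ has coefficients in $\Z_2$ and $k_{\xi_j}\equiv\ad_C^j(y)$ modulo $2$.
\end{prop}

\begin{proof}
Take $n=2j+1$. Let $L$ be the set of $\xi\in\g_n\otimes\Q_2$ for which $k_\xi$ has coefficients in $\Z_2$. By Theorem \ref{thm:two} (i), $L$ is a lattice, and $\xi\mapsto k_\xi$ embeds $L/2L$ in $\F_2\langle x,y\rangle$.

For $\xi\in L$, the element $k_\xi=\xi\cdot p_0$ lies in $W$ and in $J^np/J^{n+1}p\subset E$. By \eqref{eq:saturated}, its reduction lies in $\F_2\langle y,C\rangle$. It also lies in the free Lie algebra $\f$ on $x,y$ over $\F_2$, because the free Lie ring is a direct summand of the free associative ring. Let $\mathfrak l\subset\f$ be the Lie subalgebra generated by $y$ and $C$. By the Poincar\'e--Birkhoff--Witt theorem, $\F_2\langle y,C\rangle$ is the enveloping algebra of $\mathfrak l$, and its intersection with $\f$ is $\mathfrak l$. So $L/2L$ embeds in $\mathfrak l_n$.

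The Lie algebra $\mathfrak l$ is free on $y$ and $C$. By Lazard's elimination theorem (\cite{R}), it is the direct sum of $\F_2C$ and the free Lie algebra on the $\ad_C^i(y)$, $i\geqslant0$. These have degrees $1,3,5,\dots$, so $\dim\mathfrak l_n=\dim\g_n$. Hence $L/2L\to\mathfrak l_n$ is bijective.
\end{proof}

\begin{lem}\label{lem:two-sided}
The action of $\xi_j$ on $\Pa_{-1,2}\otimes\Q_2$ preserves $\Z_2\langle x,y\rangle$, and
$$\xi_j\cdot w\equiv\ad_C^j(y)\,w+w\,\ad_C^j(x)\pmod2 .$$
\end{lem}

\begin{proof}
Put $k=k_{\xi_j}$. We apply (P3) to $z\mapsto1-z$ and $z\mapsto z/(z-1)$, and evaluate at $\xi_j$. This gives
$$c_{1,2}=k(y,x),\qquad c_{0,1/2}=k(x,-x-y),\qquad c_{1,1/2}=k(y,-x-y).$$
These polynomials have coefficients in $\Z_2$. All three substitutions fix $C$ modulo $2$. Hence $c_{1,2}\equiv\ad_C^j(x)$ and $c_{0,1/2}\equiv\ad_C^j(x+y)\equiv c_{1,1/2}$. In particular $c_{0,1}\equiv0$. So in \eqref{eq:action} the inner terms vanish modulo $2$, while $c_{-1,d}\equiv\ad_C^j(y)$ and $c_{d,2}\equiv\ad_C^j(x)$ for $d=0,1$. For the empty word we use $c_{-1,2}=c_{-1,0}+c_{0,2}$.
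\end{proof}

\begin{rem}
Degree $3$ gives a check. Normalize $\sigma_3$ to be dual to $\zeta(3)$. The values $\mathrm{Li}_3(-1)=-\frac34\zeta(3)$ and $\sum_{n>m>0}(-1)^n/(n^2m)=\frac18\zeta(3)$ yield
$$8k_{\sigma_3}=6[x,[x,y]]+[y,[y,x]],\qquad 8c_{-1,2}(\sigma_3)=13\bigl([y,[y,x]]-[x,[x,y]]\bigr).$$
So we may take $\xi_1=8\sigma_3$.
\end{rem}

\subsection{Evaluation of the pairing}
We can now prove Theorem \ref{thm:two} (ii).

Let $K\subset\F_2\langle x,y\rangle$ be the span of the words which begin with $y$ or contain $yy$. It is a right ideal, and no word of $B$ belongs to it. It contains $y$. Since $[C,y]=xy^2+y^2x$, it also contains $\ad_C^j(y)$ for all $j\geqslant1$. By Lemma \ref{lem:two-sided} we get
\begin{equation}\label{eq:product}
\xi_{j_r}\cdots\xi_{j_1}\cdot1_{-1,2}\equiv\ad_C^{j_1}(x)\cdots\ad_C^{j_r}(x)\pmod{2,\,K}.
\end{equation}

The smallest word of $\ad_C^j(x)=\sum_i\binom ji C^ixC^{j-i}$ is $x(xy)^j$. So the smallest word on the right of \eqref{eq:product} is $x(xy)^{j_1}\cdots x(xy)^{j_r}$. Reading this word from the right recovers $(j_1,\dots,j_r)$. Consequently, in each degree $n$, the numbers
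$$\langle w\mid\xi_{j_r}\cdots\xi_{j_1}\cdot1_{-1,2}\rangle\qquad(w\in B)$$
form a square matrix over $\Z_2$ which is unitriangular modulo $2$. Its size is the number of compositions of $n$ into odd parts, which is $\dim\U_n$. Thus the $I(-1;w;2)$ with $w\in B$ of length $n$ are linearly independent and form a basis of the dual of $\U_n$.
\qed

\section{A confluence modulo a prime adjoins that prime}
This section passes from $S$ to $S\cup\{q\}$ by means of two points which collide modulo $q$.

\begin{thm}\label{thm:confluence}
Let $q\notin S$ be a prime and put $T=S\cup\{q\}$. Let $D\subset\Q$ be finite and non-empty, and let $a,b\in\Q\setminus D$. Assume that $D\cup\{a\}$ and $D\cup\{b\}$ are $S$-integral, and that $a-b$ is a $T$-unit with $\nu=\ord_q(a-b)>0$. Let $u\in D\cup\{b\}$. If $B_0$ is an $S$-basis for $(D;u,a)$ and $B$ is an $S$-basis for $(D;b,a)$, then the words
$$w_0\,e_b\,w_1\,e_b\cdots e_b\,w_r\qquad(r\geqslant0,\ w_0\in B_0,\ w_1,\dots,w_r\in B)$$
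form a $T$-basis for $(D\cup\{b\};u,a)$.
\end{thm}

\subsection{The two projections}
We describe the action of $\g_T$ on $\Pa=\Pa^{D\cup\{b\}}_{u,a}$ by forgetting first $a$ and then $b$.

Let $F^r\Pa$ be the span of the words with at least $r$ letters $e_b$, and put $P_r=F^r\Pa/F^{r+1}\Pa$. Cutting words at the letters $e_b$ gives
\begin{equation}\label{eq:cut}
P_0=\Pa^D_{u,a},\qquad P_r=\Pa^D_{u,b}\otimes(\Pa^D_{b,b})^{\otimes(r-1)}\otimes\Pa^D_{b,a}\quad(r\geqslant1).
\end{equation}
All the factors are motives over $\Z[1/S]$.

\begin{lem}\label{lem:projections}
{\rm (i).} We have $\tau_q\cdot w=\nu\,we_b$ for all $w\in\Pa$.

{\rm (ii).} The subalgebra $\g_S\subset\g_T$ preserves each $F^r\Pa$, and \eqref{eq:cut} is an identification of $\g_S$-modules.
\end{lem}

\begin{proof}
(i). The set $D\cup\{b\}$, obtained by forgetting $a$, is $S$-integral. So (P2) gives $c_{s,t}(\tau_q)=0$ and $c_{s,a}(\tau_q)=\nu e_b$ for $s,t\in D\cup\{b\}$. Only the last term of \eqref{eq:action} remains.

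(ii). Formula \eqref{eq:action} only inserts letters, so it preserves the filtration. On $P_r$ we may put $e_b=0$ in each inserted polynomial $c_{s,t}(\xi)$. By (P1), this gives the corresponding polynomial for $D$, where the puncture $b$ is forgotten. Then \eqref{eq:action} is the action on the tensor product \eqref{eq:cut}.
\end{proof}

Write $w\mapsto\sum w'\otimes w''$ for the coproduct. For $r\geqslant1$ we define
$$\Theta:P_{r-1}\otimes\Pa^D_{b,a}\to P_r,\qquad m\otimes w\mapsto\sum m\,\iota(w')\,e_b\,w''.$$
In terms of paths, $\Theta$ continues a path ending at $a$ by going to $b$ along the inverse of $w$, turning around $b$, and returning along $w$. It is $\g_S$-equivariant by (P1) and Lemma \ref{lem:projections} (ii). For homogeneous $w$ we have
\begin{equation}\label{eq:triangular}
\Theta(m\otimes w)=m\,e_b\,w+(\text{words with fewer than $\deg w$ letters after the last $e_b$}).
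\end{equation}
In particular $\Theta$ is bijective.

\subsection{Evaluation of the pairing}
We determine the orbit of the empty word on each $P_r$, and then finish the proofs.

Since $\g_T$ is a free product, we have $\U_T=\bigoplus_{r\geqslant0}\U^{(r)}$ with
$$\U^{(0)}=\U_S,\qquad \U^{(r)}=\U_S\,\tau_q\,\U^{(r-1)}\simeq\U_S\otimes\U^{(r-1)}.$$
By Lemma \ref{lem:projections}, $h\mapsto h\cdot1_{u,a}$ sends $\U^{(r)}$ into $F^r\Pa$. It induces a $\U_S$-linear map $o_r:\U^{(r)}\to P_r$. Let $R_r$ be the image of $o_r$, and put $R=\U_S\cdot1_{b,a}\subset\Pa^D_{b,a}$.

\begin{prop}\label{prop:key}
Under the hypotheses of Theorem \ref{thm:confluence}, each $o_r$ is injective, and $R_r=\Theta(R_{r-1}\otimes R)$ for $r\geqslant1$.
\end{prop}

\begin{proof}
The map $o_0$ is injective because $(D;u,a)$ is $S$-free. For $h\in\U_S$ and $g\in\U^{(r-1)}$ we have
\begin{align*}
o_r(h\tau_qg)&=\nu\,h\cdot\Theta\bigl(o_{r-1}(g)\otimes1_{b,a}\bigr)\\
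&=\nu\,\Theta\Bigl(\sum o_{r-1}(h'g)\otimes h''\cdot1_{b,a}\Bigr).
\end{align*}
The first equality is Lemma \ref{lem:projections} (i), and the second uses the equivariance of $\Theta$ and $o_{r-1}$. So $o_r$ is the composite of three maps:
\begin{itemize}
\item
The map $\U_S\otimes\U^{(r-1)}\to\U^{(r-1)}\otimes\U_S$ sending $h\otimes g$ to $\sum h'g\otimes h''$. It is bijective, with inverse $g\otimes h\mapsto\sum h''\otimes\iota(h')g$, where $\iota$ is the antipode of $\U_S$.
\item
The tensor product of $o_{r-1}$ with $h\mapsto h\cdot1_{b,a}$. It is injective by induction and because $(D;b,a)$ is $S$-free. Its image is $R_{r-1}\otimes R$.
\item
The bijection $\nu\Theta$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:confluence}]
Let $B_r$ be the set of the listed words with $r$ letters $e_b$. Let $\pi_r$ and $\pi$ be the maps which discard the words outside $B_r$ and $B$ respectively. We claim that $\pi_r$ maps $R_r$ bijectively onto the span of $B_r$. For $r=0$ this is a hypothesis. Let $r\geqslant1$. Grade $R_{r-1}\otimes R$ by the degree of the second factor, and grade the span of $B_r$ by the length of $w_r$. By \eqref{eq:triangular}, the map $\pi_r\Theta$ is block triangular for these gradings. Its diagonal part is $\pi_{r-1}\otimes\pi$, which is bijective by induction. Proposition \ref{prop:key} now gives the claim.

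Consider the map from $\U_T$ to the span of $\bigcup_rB_r$ which applies an element to $1_{u,a}$ and discards all other words. It is block triangular with respect to $r$, and its diagonal blocks $\pi_ro_r$ are bijective. In each degree there are finitely many blocks, so the map is bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $S=\{2\}$, $q=3$, $D=\{0,1\}$, $u=b=-1$ and $a=2$ in Theorem \ref{thm:confluence}. For both $B_0$ and $B$ use the set in Theorem \ref{thm:two} (ii). We find that the products of the words $e_{-1}$ and $e_0(e_0e_1)^j$ form a $\{2,3\}$-basis for $(\{-1,0,1\};-1,2)$. The translation $z\mapsto z+1$ turns this into the statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main} {\rm (i)--(iii)}]
Put $T=\{2,3\}$.

(i). Let $D=\{0,1,2,3\}$. The kernel of the outer action of $\g_T$ on $\f_D$ is a graded ideal. A homogeneous element $\xi$ of degree at least $2$ in this ideal has $c_{0,3}(\xi)=0$ by Lemma \ref{lem:outer}. Putting $e_3=0$ and using Theorem \ref{thm:main}, we get $\xi=0$. So the ideal lies in degree $1$, hence is central, hence is zero. The group $\mathbb G_m$ acts faithfully on the abelianization of $\f_D$. Thus even the outer action of $G_T$ on $\f_D$ is faithful. By Tannakian duality, the finite-dimensional quotients of $\f_D$ generate the category.

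(ii). By (P3) and Theorem \ref{thm:two}, the triples $(\{0,1\};0,\frac12)$ and $(\{0,1\};-1,\frac12)$ are $\{2\}$-free; use $z\mapsto z/(z-1)$ and $z\mapsto1/z$ respectively. Apply Theorem \ref{thm:confluence} with $q=3$, $u=0$, $b=-1$ and $a=\frac12$. It shows that the $I(0;w;\frac12)$, with $w$ a word in $e_0,e_1,e_{-1}$, span $A_T$.

By \cite{DG}, \S2, there is a point $g\in U_T(\C)$ such that the Betti realization of any motive is obtained from its de Rham realization by multiplying degree $m$ by $(2\pi i)^m$ and then applying $g$. So every period is a $\Q[(2\pi i)^{\pm1}]$-linear combination of values $f(g)$ with $f\in A_T$. The straight path from $0$ to $\frac12$ has the form $g\cdot(1+\sum_{m\geqslant1}(2\pi i)^mv_m)$, with $v_m$ rational of degree $m$. Hence the regularized integral along it of a word $w$ of length $n$ equals
$$I(0;w;\tfrac12)(g)+\sum_{m=1}^n(2\pi i)^mf_m(g),\qquad f_m\in A_T,\quad\deg f_m=n-m.$$
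By induction on the degree, every $f(g)$ is a $\Q[2\pi i]$-linear combination of these real integrals. For words which do not begin with $e_0$, the integrals are, up to sign, the series in the statement. Their span is an algebra containing $\log2=\sum_{n\geqslant1}1/(2^nn)$. So it contains the other regularized integrals as well.

(iii). The $\ell$-adic realization $\mathrm{Ext}^1(\Q(0),\Q(m))\otimes\Q_\ell\to H^1(G_\Q,\Q_\ell(m))$ is injective for motives over $\Z[1/6]$. This is Kummer theory for $m=1$, and the theorem of Soul\'e (Rognes and Weibel for $\ell=2$) for $m>1$; see \cite{HM}. So the Zariski closure of the image of $G_\Q$ in $G_T\otimes\Q_\ell$ maps onto $\mathbb G_m\ltimes U_T^{\mathrm{ab}}$, and is therefore the whole group. By the proof of (i), its outer action is faithful.
\end{proof}

\section{No other set of at most two primes suffices}
The last result, together with \cite{B}, \cite{De10} and Theorem \ref{thm:main}, gives Corollary \ref{cor:main} (iv).

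\begin{thm}\label{thm:negative}
If $|S|\leqslant2$ and $S$ is none of $\emptyset$, $\{2\}$, $\{2,3\}$, then $A_S^{\mathrm{int}}\neq A_S$.
\end{thm}

\begin{proof}
It is enough to find a non-zero homogeneous $\xi\in\g_S$ of degree at least $2$ which acts on $\f_D$ as an inner derivation for every $S$-integral $D$. Indeed, by Lemma \ref{lem:outer} all generators of $A_S^{\mathrm{int}}$ then vanish at $\xi$. So do their products, since $\xi$ is primitive.

Let $q$ be the largest prime in $S$, and let $\mathfrak k$ be the ideal of $\g_S$ generated by $\tau_q$. By (P2) and \eqref{eq:action}, up to an inner derivation $\tau_q$ acts on $\f_D$ by
\begin{equation}\label{eq:braid}
e_d\mapsto\sum_{d'\neq d}\ord_q(d-d')\,[e_{d'},e_d].
\end{equation}
If $|D|\leqslant2$, this derivation is inner, and hence all of $\mathfrak k$ acts by inner derivations. When $2\notin S$, every $S$-integral set has at most two elements, and $\xi=[\tau_q,\sigma_3]$ has the required property.

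There remains the case $S=\{2,q\}$ with $q\geqslant5$. Then $|D|\leqslant3$, because $3\notin S$. Let $|D|=3$. The curve $\mathbb A^1\setminus D$ is a fibre of a projection $\M_{0,5}\to\M_{0,4}$. At any rational point of this fibre, the fundamental Lie algebras form an exact sequence
$$0\to\f_D\to\mathfrak P_5\to\f_{\{0,1\}}\to0$$
of motives over $\Q$ (\cite{DG}, \S3), where $\mathfrak P_5$ is the five-strand sphere braid Lie algebra. Let $\mathfrak t$ be the image of $\mathfrak P_5$ in the outer derivations of $\f_D$. It is a quotient of $\f_{\{0,1\}}$, so $\dim\mathfrak t_n\leqslant2^n$. It is normalized by $\g_S$, because the sequence is motivic. It contains \eqref{eq:braid}, which is a linear combination of the actions of the standard generators $t_{dd'}$ of $\mathfrak P_5$. Hence it contains the image of $\mathfrak k$.

The $S$-unit equation has finitely many solutions by the theorem of Siegel and Mahler. So there are only finitely many such $D$ up to affine transformations, say $c$ of them. If no $\xi$ as above existed, we would have $\dim\mathfrak k_n\leqslant c\,2^n$ for all $n\geqslant2$. The Hilbert series of the enveloping algebra of $\mathfrak k$ would then converge for $|t|<\frac12$. But by elimination, $\mathfrak k$ is free on a graded space with Hilbert series $H(t)=t(1-t^2)/(1-t-t^2)$. Since $H(\frac12)=\frac32>1$, the series $1/(1-H(t))$ has a pole in $(0,\frac12)$. This contradiction completes the proof.
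\end{proof}

\end{document}
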